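\documentclass[11pt]{amsart}

\usepackage{mathtools,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\DD{\mathbb D}
\newcommand\EE{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\RR{\mathbb R}
\newcommand\TT{\mathbb T}
\newcommand\bZ{\mathbf Z}
\newcommand\bz{\boldsymbol z}
\newcommand\cD{\mathcal D}
\newcommand\cL{\mathcal L}
\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}
\newcommand\eps{\varepsilon}
\newcommand\jb[1]{\langle #1\rangle}

\title[Newton's equations with rough forces]{Propagation of chaos for Newton's equations with rough forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Vlasov equation from Newton's equations on the $d$-dimensional torus, without noise or cutoff, for every force in $L^p$ with $p>p_d$, where $p_d<2$ is explicit.
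The force needs no derivative, sign or symmetry.
In dimension three $p_3\approx1.678$, while the best previous exponent was about $1.796$.
For $d\ge6$, slightly more than $\frac{d+1}{2(d-1)}$ derivatives of the force suffice to cover the whole range below the critical regularity $H^{-1/2}$.
In both cases we show that the likelihood ratio of the particle system with respect to independent particles stays bounded in probability, on every time interval on which the Vlasov solution is regular.
Propagation of chaos in total variation for $o(N)$ particles, convergence of trajectories and a central limit theorem follow.
\end{abstract}

\maketitle

\section{Introduction}

The Vlasov equation describes a large system of classical particles in which each particle feels only the average field of the others.
The reasoning behind it is a law of large numbers: if the particles are roughly independent, then the sum of the many small forces acting on one of them is close to its mean.
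The difficulty is to show that independence survives the dynamics.
For Lipschitz forces this was done by Braun and Hepp \cite{BH} and Dobrushin \cite{Dob}; see \cite{Szn} for the probabilistic theory of propagation of chaos.
Forces with a mild point singularity were treated by Hauray and Jabin \cite{HJ}, and the Coulomb force with a vanishing cutoff by Lazarovici and Pickl \cite{LP}.

This paper is concerned with the following question: \emph{how much integrability of the force $K$ is needed for the mean-field limit, if nothing else is known about $K$?}
Jabin and Wang \cite{JW} proved that $K\in L^\infty$ is enough, and Bresch, Duerinckx and Jabin \cite{BDJ} that $K\in L^2$ is.
Duerinckx and Jabin \cite{DJ1} then went below $L^2$, which gave the first derivation of the planar Vlasov--Poisson system without cutoff.
In dimension three their condition, as recalled in the introduction of \cite{HL}, is $K\in L^{6/(3+2s)}$ with $s<(19-\sqrt{265})/16$, that is, $K\in L^p$ with $p>1.796\ldots$
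A natural target is $p=2d/(d+1)$, the smallest exponent for which $L^p\subset H^{-1/2}$.
Indeed, $H^{-1/2}$ is identified in \cite{DJ2} as the critical regularity for the limiting fluctuations to remain absolutely continuous with respect to those of independent particles.

We prove the mean-field limit for every $K\in L^p$ with $p>p_d$, where
\begin{equation}
\label{eq:pd}
	p_d:=\frac{5d+2+\sqrt{9d^2+4d+4}}{4(d+1)},\qquad p_2=1.577\ldots,\quad p_3=1.678\ldots
\end{equation}
In dimension $d\ge6$ we cover the whole subcritical range, provided $K$ has $\sigma>\frac{d+1}{2(d-1)}$ derivatives.
The results hold as long as the Vlasov solution is regular.
They do not answer the question completely.
For forces with no smoothness the range $2d/(d+1)<p\le p_d$ is left open, and the three-dimensional Coulomb force is not covered.

The proof follows the log-likelihood ratio between the interacting and the independent particles along each trajectory, and stops it at a level $L$.
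Up to that time, Liouville's theorem bounds the law of the system by $e^L$ times a product law, so every estimate can be made for independent particles.
We split $K$ according to both frequency and amplitude.
The contribution of each piece is predicted by a backward transport equation for two independent particles, over a time window whose length depends on both parameters.
The prediction error contains $K$ only as a multiplier, and derivatives fall only on the smooth piece being predicted.
Moments of order $L$ then absorb the factor $e^L$.

The closest work is the recent paper of Duerinckx and Jabin \cite{DJ2}.
They study the same likelihood ratio, exploit the gain obtained by averaging the force in time, and reduce the problem to estimates under the product law.
They also identify the limit of the ratio, which we do not attempt.
Their theorem is stated for short times, with an extension announced, and it requires Sobolev regularity of $K$: a full derivative for $d\ge3$, and more precisely $K\in W^{1,2d/(d+3)}$ for $d\ge6$.
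For differentiable power laws in low dimension, it allows somewhat stronger singularities than \eqref{eq:pd} does.
Nam and Nguyen \cite{NN} need only the bound $|K(x)|\lesssim|x|^{-\gamma}$ with $\gamma<(d+1)/2$, for odd $K$ on $\RR^d$, but they add a vanishing noise to the dynamics.
He and Lin \cite{HL} treat the repulsive three-dimensional Coulomb force for short times by a different method, based on a detailed analysis of close encounters.

Several of our tools are borrowed.
The $L^2$ estimate in Lemma \ref{lem:disp} is a form of the averaging lemma of \cite{GLPS}, and related $TT^*$ arguments appear in \cite{NN}.
The backward equation plays the role of the perturbed test function of \cite{PSV}, and the maximal inequality uses the dyadic argument of Rademacher and Menshov.
Choosing the order of a moment according to the level to be excluded goes back to Yudovich \cite{Yud}; it was used for transported Gaussian measures by Tzvetkov \cite{Tzv}.

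Section \ref{sec:results} describes the setting and states the results.
Section \ref{sec:proofs} contains the remaining proofs.

\section{Setting and main results}
\label{sec:results}

\subsection{Setting and notation}

Fix $d\ge2$ and $T>0$.
Points of $\DD:=\TT^d\times\RR^d$ are written $z=(x,v)$, and $\jb v:=(1+|v|^2)^{1/2}$.
Given a Borel function $K\in L^p(\TT^d;\RR^d)$ with $p>1$, we consider $N\ge3$ particles $Z^i=(X^i,V^i)$ obeying
\begin{equation}
\label{eq:newton}
	\dot X^i_t=V^i_t,\qquad \dot V^i_t=\frac1{N-1}\sum_{j\ne i}K(X^i_t-X^j_t),\qquad i=1,\dots,N,
\end{equation}
and we put $\bZ:=(Z^1,\dots,Z^N)$.
The associated Vlasov equation is
\begin{equation}
\label{eq:vlasov}
	\partial_tf+\cL_tf=0,\qquad \cL_t:=v\cdot\nabla_x+(K*\rho_t)\cdot\nabla_v,\qquad \rho_t:=\int f_t\,dv.
\end{equation}
We work under the following condition on its solution.
\begin{itemize}
	\item[(Reg)] The function $f\in C^\infty([0,T]\times\DD)$ is a positive solution of \eqref{eq:vlasov} with $\int f_t=1$.
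	Uniformly in $(t,x)$, each $\partial_z^\beta f$ decays faster than any power of $\jb v$, and each $\partial_z^\beta a$ grows at most polynomially in $v$, where $a:=\nabla_v\log f$.
\end{itemize}
Since $\log f$ is transported, the condition on $a$ follows from the condition on $f$ when the derivatives of $\log f_0$ grow polynomially.
We write $F_t:=f_t^{\otimes N}$.

For a force that is only in $L^p$, solutions of \eqref{eq:newton} are not known to be unique or global.
We therefore consider all solutions that are compatible with Liouville's theorem, in the spirit of \cite{Amb}.
A \emph{Liouville solution} is a continuous process $(\bZ_t)_{t\in[0,T]}$ with values in the one-point compactification of $\DD^N$ that satisfies the two conditions below.
There, $\zeta\in(0,T]\cup\{\infty\}$ is the first time at which $\bZ$ reaches the point at infinity.
\begin{itemize}
	\item[(S1)] $\bZ_0$ has density $F_0$. Almost surely, before time $\zeta$, the path $\bZ$ is locally absolutely continuous and satisfies \eqref{eq:newton} for a.e.\ $t$.
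	\item[(S2)] For every $t\in[0,T]$ and every Borel function $\psi\ge0$,
	\[
		\EE\big[1_{\{t<\zeta\}}\psi(\bZ_t)/F_0(\bZ_0)\big]\le\int_{\DD^N}\psi(\bz)\,d\bz .
	\]
\end{itemize}

\begin{remark}
\label{rem:existence}
	If \eqref{eq:newton} has an almost everywhere defined, volume preserving flow, then this flow, started from $F_0$, is a Liouville solution.
	An exchangeable Liouville solution exists for every $K\in L^p$ with $p>1$. This is shown at the start of Section \ref{sec:proofs}.
\end{remark}

We write $\|\cdot\|_r$ for the norm of $L^r(\TT^d)$, and $\|\cdot\|_{r,t}$ for that of $L^r(\DD^n,f_t^{\otimes n})$, whatever $n$ is.
A function on $\DD^n$ is \emph{centered} at time $t$ if its integral against $f_t$ in any one variable vanishes.
For $Q:\TT^d\to\RR^d$ and $g:\DD^2\to\RR$ we set
\[
	\widetilde Q_t(z,z'):=Q(x-x')-Q*\rho_t(x),\qquad U(g)(\bz):=\frac1{N-1}\sum_{i\ne j}g(z_i,z_j).
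\]
Unless indicated otherwise, constants, including those implicit in $\lesssim$, depend only on $d$, $T$, $f$, $K$ and the fixed exponents.

\subsection{Bounds on the likelihood ratio}

Our main object is the process
\[
	H_t:=\log F_0(\bZ_0)-\log F_t(\bZ_t)\quad\text{for } t<\zeta,\qquad H_t:=+\infty\quad\text{for } t\ge\zeta .
\]
For a volume preserving flow, $e^{H_t}$ is the density of the law of $\bZ_t$ with respect to $F_t$, evaluated at $\bZ_t$.
Because $F_t$ vanishes at infinity uniformly in $t$, the process $H$ is continuous with values in $(-\infty,+\infty]$.
Condition (S2) can be rewritten as
\begin{equation}
\label{eq:dom}
	\EE\big[e^{-H_t}\Psi(\bZ_t)\big]\le\|\Psi\|_{1,t}\qquad\text{for all Borel }\Psi\ge0,
\end{equation}
where the integrand is zero on $\{t\ge\zeta\}$.
We assume that the force satisfies one of two conditions.
\begin{itemize}
	\item[(K1)] $K\in L^p$ for some $p>p_d$, with $p_d$ given by \eqref{eq:pd}.
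	\item[(K2)] $d\ge6$ and $K\in W^{\sigma,q}$, where $\frac{d+1}{2(d-1)}<\sigma\le1$ and $\frac dq-\sigma<\frac{d+1}2$.
\end{itemize}
The last inequality says that the scaling of $W^{\sigma,q}$ is strictly better than that of $H^{-1/2}$.

\begin{theorem}
\label{thm:main}
	Assume (Reg) and either (K1) or (K2).
	There are $c,C>0$ such that, for any choice of a Liouville solution for each $N$,
	\begin{equation}
	\label{eq:main}
		\limsup_{N\to\infty}\PP\Big(\sup_{t\in[0,T]}H_t>L\Big)\le Ce^{-cL}\qquad\text{for all }L\ge0.
	\end{equation}
\end{theorem}

In particular $\PP(\zeta\le T)\to0$.
Moreover, by \eqref{eq:dom}, any sequence of events whose probability under $F_t$ tends to zero also has vanishing probability for $\bZ_t$.
In other words, the law of the system is contiguous to the product law.

We will use this in an integrated form.
If $\Psi^N_t\ge0$ is jointly measurable, then \eqref{eq:dom}, Markov's inequality on $\{\sup_tH_t\le L\}$ and \eqref{eq:main} give
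\begin{equation}
\label{eq:transfer}
	\int_0^T\Psi^N_t(\bZ_t)\,dt=O_\PP\Big(\int_0^T\|\Psi_t^N\|_{1,t}\,dt\Big).
\end{equation}
Here $O_\PP$ denotes asymptotic boundedness in probability.
In such statements the values assigned on $\{\zeta\le T\}$ are irrelevant.

\subsection{Propagation of chaos}

Let $\Phi_{r,t}=(\Phi^x_{r,t},\Phi^v_{r,t})$ be the characteristic flow of \eqref{eq:vlasov} from time $t$ to time $r$.
It preserves volume and maps $f_t$ to $f_r$.
As in \cite{Szn}, we couple the system to the independent particles $\bar Z^i_t:=\Phi_{t,0}(Z^i_0)$.

\begin{corollary}
\label{cor:chaos}
	Under the assumptions of Theorem \ref{thm:main}, the following hold.
	\begin{itemize}
		\item[(i)] If the solutions are exchangeable and $k_N/N\to0$, then
		\[
			\sup_{t\in[0,T]}d_{\mathrm{TV}}\big(\mathrm{Law}(Z^1_t,\dots,Z^{k_N}_t),\,f_t^{\otimes k_N}\big)\longrightarrow0 .
		\]
		\item[(ii)] For every $p\in(1,2]$ such that $K\in L^p$,
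		\[
			\frac1N\sum_{i=1}^N\sup_{t\in[0,T]}|Z^i_t-\bar Z^i_t|=O_\PP\big(N^{1/p-1}\big).
		\]
	\end{itemize}
\end{corollary}

\begin{proof}
	Let $\Omega_L:=\{\sup_tH_t\le L\}$, with $L$ and $N$ so large that $\PP(\Omega_L)\ge1/2$.
	The law of $\bZ_t$ given $\Omega_L$ is exchangeable, and by \eqref{eq:dom} its density is at most $2e^LF_t$.
	By superadditivity of relative entropy, its $k$-particle marginal has entropy at most $(L+\log2)/\lfloor N/k\rfloor$ relative to $f_t^{\otimes k}$.
	Apply Pinsker's inequality, and let $N\to\infty$ and then $L\to\infty$, to get (i).

	Since $K*\rho_t$ is Lipschitz, Gronwall's lemma gives
	\[
		\sup_t|Z^i_t-\bar Z^i_t|\lesssim\int_0^T\Big|\frac1{N-1}\sum_{j\ne i}\widetilde K_t(Z^i_t,Z^j_t)\Big|\,dt .
	\]
	Split $K$ at height $\lambda=N^{1/p}$.
	Under $F_t$ the integrand then has mean $\lesssim\lambda^{1-p}+N^{-1/2}\lambda^{1-p/2}\lesssim N^{1/p-1}$.
	Thus (ii) follows from \eqref{eq:transfer}.
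\end{proof}

\begin{remark}
	Condition (K1) covers every measurable force with $|K(x)|\lesssim|x|^{-\gamma}$ and $\gamma<d/p_d$.
	This means $\gamma<3-\sqrt3\approx1.268$ for $d=2$, and $\gamma<(17-\sqrt{97})/4\approx1.788$ for $d=3$.
	It also covers forces that are unbounded on every open set.
\end{remark}

\subsection{Fluctuations}

For $\varphi\in C^1_b(\DD)$, put
\[
	W_t^N(\varphi):=\frac1{\sqrt N}\sum_{i=1}^N\Big(\varphi(Z^i_t)-\int\varphi f_t\Big)
\]
and
\[
	A_t\varphi(z'):=\int K(x-x')\cdot\nabla_v\varphi(z)f_t(z)\,dz .
\]
The fluctuations are transported by the linearized Vlasov equation, which we write in dual form.

\begin{proposition}
\label{prop:clt}
	Under the assumptions of Theorem \ref{thm:main}, let $t\in[0,T]$ and $\varphi\in C_b^1(\DD)$.
	Let $(\varphi_r)_{r\le t}$ solve
	\begin{equation}
	\label{eq:dual}
		\partial_r\varphi_r+\cL_r\varphi_r+A_r\varphi_r=0,\qquad\varphi_t=\varphi .
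	\end{equation}
	Then $W^N_t(\varphi)-W^N_0(\varphi_0)\to0$ in probability.
	Hence $W_t^N(\varphi)$ converges in law to a centered Gaussian variable with variance $\mathrm{Var}_{f_0}(\varphi_0)$.
\end{proposition}

\section{Proofs}
\label{sec:proofs}

We first check that the class of solutions is not empty.

\begin{proof}[Proof of Remark \ref{rem:existence}]
	The first assertion is a change of variables.
	For the second, fix $N$ and take smooth forces $K_n\to K$ in $L^p$.
	The corresponding classical solutions $\bZ^n$ are exchangeable, satisfy (S2), and have densities bounded by $\sup F_0$.
	Hence, for $\psi\in C_c^\infty(\DD^N)$, the quantity $\EE\int_0^T|\frac d{dt}\psi(\bZ^n_t)|^p\,dt$ is bounded in $n$.
	Countably many such $\psi$ generate the topology of the compactification, so a subsequence of $(\bZ^n)$ converges in law to a continuous exchangeable process $\bZ$.
	By Fatou's lemma, $\EE[\psi(\bZ_t)/F_0(\bZ_0)]\le\int\psi$ for $0\le\psi\in C_c(\DD^N)$.
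	This gives (S2), and the same density bound for $\bZ_t$ on $\DD^N$.

	Let $b_m$ be the vector field in \eqref{eq:newton} with force $K_m$.
	The density bound gives
	\[
		\EE\Big|\psi(\bZ^n_t)-\psi(\bZ_0^n)-\int_0^tb_m\cdot\nabla\psi(\bZ^n_r)\,dr\Big|\le C_{\psi,N}\|K_m-K_n\|_1 .
	\]
	Letting $n\to\infty$ and then $m\to\infty$ yields (S1).
\end{proof}

\subsection{Decomposition of the force}

We begin by fixing the exponents.
Under (K1), put $\sigma:=0$ and $q:=p$.
In both cases define $\gamma$, $s$ and $p$ by
\[
	\gamma:=\frac dq-\sigma=\frac d2+s=\frac dp,
\]
and let $p'$ be the conjugate exponent of $p$.
On the torus we are free to decrease $q$, so we may assume that $s>0$, that is, $p<2$.
Under (K2), Sobolev's inequality gives $K\in L^p$.

Under (K1), the inequality $p>p_d$ means that $s<s_d$, where $s_d$ is the smaller root of $2s^2-(3d+2)s+d$.
One has $s_d<1/3$ and $s_2=2-\sqrt3<3/10$.
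In this case we set
\begin{equation}
\label{eq:eta1}
	\eta:=1-2s\Big(\frac32+\frac{1-s}d\Big)=\frac{2s^2-(3d+2)s+d}{d}>0 .
\end{equation}
Under (K2) we have $s<1/2$.
We decrease $q$ until $s$ is so close to $1/2$ that
\begin{equation}
\label{eq:eta2}
	\eta:=\min\Big\{1-2s,\ \sigma-\frac{d/2+1-s}{d-1}\Big\}>0 .
\end{equation}
In all cases,
\begin{equation}
\label{eq:range}
	0<s<\frac12,\qquad \frac32<p<2,\qquad 5s<1+\frac d4 .
\end{equation}

From now on $\mu\ge1$ and $\ell\in[1/\mu,1]$ are powers of two.
The first is a frequency, and the second encodes an amplitude.
Let $\ell_N:=(N\log N)^{-1/(d-\gamma)}$.

\begin{lemma}
\label{lem:decomp}
	There are trigonometric polynomials $\kappa_{\mu,\ell}$, depending on $N$, with the following properties.
	\begin{itemize}
		\item[(i)] If $\mu>1$, the Fourier coefficients of $\kappa_{\mu,\ell}$ vanish for $|\xi|<\mu/2$. For all $\mu$ and $1\le r\le\infty$,
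		\[
			\|\kappa_{\mu,\ell}\|_r+\mu^{-1}\|\nabla\kappa_{\mu,\ell}\|_r\lesssim(\mu\ell)^{-\sigma}\ell^{d/r-\gamma}.
		\]
		\item[(ii)] $\kappa_{\mu,\ell}=0$ if $\ell<\ell_N/2$.
		\item[(iii)] The series $\sum_\mu\big(\sum_\ell\kappa_{\mu,\ell}\big)$ converges in $L^1$ to a function $K^N$, and $N\|K-K^N\|_1\to0$.
	\end{itemize}
\end{lemma}

\begin{proof}
	Let $P_\mu$ be the usual smooth Littlewood--Paley projections, with symbols supported in $\{\mu/2\le|\xi|\le2\mu\}$ for $\mu>1$ and in $\{|\xi|\le2\}$ for $\mu=1$.
	Fix $\mu$ and a function $g$ with $\|g\|_q\lesssim1$.
	We partition $\TT^d$ into sets $S_\ell$.
	For $\ell=1,\frac12,\dots,\frac2\mu$ in turn, $S_\ell$ consists of the points not yet assigned at which $|g|\le\ell^{-d/q}$.
	The set $S_{1/\mu}$ is what remains.

	If $\ell<1$, then $|g|>(2\ell)^{-d/q}$ on $S_\ell$.
	Thus $\|g1_{S_\ell}\|_1\lesssim\ell^{d-d/q}$ for all $\ell$.
	We also have $\|P_\mu(g1_{S_\ell})\|_\infty\lesssim\ell^{-d/q}$: for $\ell>1/\mu$ by the definition of $S_\ell$, and for $\ell=1/\mu$ by the $L^1$ bound and Bernstein's inequality.
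	By interpolation and Bernstein's inequality, the functions $\mu^{-\sigma}P_\mu(g1_{S_\ell})$ satisfy (i).
	They add up to $\mu^{-\sigma}P_\mu g$.

	Under (K1), take these functions with $g=K^N:=K1_{\{|K|\le\ell_N^{-\gamma}\}}$.
	Then $S_\ell$ is empty for $\ell<\ell_N/2$, and $\|K-K^N\|_1\lesssim\ell_N^{d-\gamma}$.

	Under (K2), take $g=\mu^\sigma(P_{\mu/2}+P_\mu+P_{2\mu})K$ with $P_{1/2}:=0$, so that $\mu^{-\sigma}P_\mu g=P_\mu K$, and discard the pieces with $\ell<\ell_N$.
	Their $L^1$ norms sum to at most a constant times
	\[
		\sum_{\ell<\ell_N}\sum_{\mu\ge1/\ell}(\mu\ell)^{-\sigma}\ell^{d-\gamma}\lesssim\ell_N^{d-\gamma}.
	\]
	In both cases (iii) follows, as $\ell_N^{d-\gamma}=1/(N\log N)$.
\end{proof}

\subsection{Estimates for independent particles}

This subsection involves only the product law.
We start with two standard bounds for $U$-statistics.

\begin{lemma}
\label{lem:ustat}
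	\begin{itemize}
		\item[(i)] If $g:\DD^2\to\RR$ is centered at time $t$ and $m\ge2$ is even, then
		\[
			\|U(g)\|_{m,t}\le2m\|g\|_{2,t}+C_mN^{-1/m}\|g\|_{m,t},\qquad\text{with }C_2=0 .
		\]
		\item[(ii)] If $g:\DD^3\to\RR$ is centered at time $t$, then
		\[
			\Big\|\sum_{i,j,l\text{ distinct}}g(z_i,z_j,z_l)\Big\|_{1,t}\lesssim N^{3/p}\|g\|_{p,t}.
		\]
	\end{itemize}
\end{lemma}

\begin{proof}
	Expand the $m$-th moment of $U(g)$.
	A term vanishes if some index occurs only once.
	There are at most $(2m-1)!!\,N^m\le m^mN^m$ terms in which every index occurs exactly twice.
	Each is a product of traces over cycles of length at least two, so it is bounded by the product $\|g\|_{2,t}^m$ of the Hilbert--Schmidt norms.
	The other terms number $O_m(N^{m-1})$, and each is at most $\|g\|_{m,t}^m$ by H\"older's inequality.
	For $m=2$ there are none.
	This proves (i).

	For (ii), assume $\|g\|_{p,t}=1$ and split $g$ at height $\lambda=N^{3/p}$.
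	Center both parts in each variable, which multiplies their norms by at most $8$.
	Use orthogonality for the bounded part and the triangle inequality for the other.
	The result is $\lesssim N^{3/2}\lambda^{1-p/2}+N^3\lambda^{1-p}=2N^{3/p}$.
\end{proof}

By (Reg), all spatial derivatives of $K*\rho_t$ are bounded.
Hence all $z$-derivatives of $\Phi_{r,t}$ of positive order are bounded, and so is $\Phi^v_{r,t}(z)-v$.
Write
\begin{equation}
\label{eq:flow}
	\Phi^x_{r,t}(z)=x+(r-t)\,\Xi_{r,t}(z),
\end{equation}
where $\Xi_{r,t}$ is the average velocity between the times $t$ and $r$.
Choose $t_*\in(0,1]$ such that $|\nabla_v\Xi_{r,t}-\mathrm{Id}|\le1/2$ whenever $|r-t|\le t_*$.
For such times, $v\mapsto\Xi_{r,t}(x,v)$ is a diffeomorphism of $\RR^d$ at bounded distance from the identity, and the derivatives of its inverse are uniformly bounded.

\begin{lemma}
\label{lem:disp}
	Let $\kappa$ be a smooth real function on $\TT^d$. If $\mu>1$, assume that its Fourier coefficients vanish for $|\xi|<\mu/2$.
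	Let $J\subset[t,t+t_*]\cap[0,T]$ be an interval, and let $w(r,z,z')$ satisfy $|\partial_{z'}^\beta w|\le\jb v^n\jb{v'}^n$ for $|\beta|\le2$.
	Define
	\begin{align*}
		\cT(z,z')&:=\int_J\kappa\big(\Phi^x_{r,t}(z)-\Phi^x_{r,t}(z')\big)\,w(r,z,z')\,dr,\\
		\overline\cT(y)&:=\int|\cT(x,v,x-y,v')|\,f_t(x,v)f_t(x-y,v')\,dx\,dv\,dv'.
	\end{align*}
	Then, with constants that also depend on $n$,
	\begin{itemize}
		\item[(i)] $\|\overline\cT\|_2\lesssim\|\cT\|_{2,t}\lesssim(|J|/\mu)^{1/2}\|\kappa\|_2$;
		\item[(ii)] $\|\overline\cT\|_1=\|\cT\|_{1,t}\lesssim|J|\,\|\kappa\|_1$ and $\|\overline\cT\|_\infty\lesssim|J|\,\|\kappa\|_\infty$;
		\item[(iii)] $\|\overline\cT\|_\infty\lesssim|J|\,R^{-d}\|\kappa\|_1$ if $r-t\ge R/2$ on $J$.
	\end{itemize}
\end{lemma}

\begin{proof}
	The first inequality in (i) follows from the Cauchy--Schwarz inequality, since $\rho_t$ is bounded.
	For the second, fix $z$ and put $x_r:=\Phi^x_{r,t}(z)$.
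	Expanding the square, write
	\[
		\int|\cT(z,z')|^2f_t(z')\,dz'=\iint_{J^2}I(r,r')\,dr\,dr'.
	\]
	In $I(r,r')$ change variables, first to $(y,u')=\Phi_{r',t}(z')$ and then from $u'$ to $u=\Xi_{r,r'}(y,u')$.
	This gives
	\[
		I(r,r')=\iint\kappa\big(x_r-y-(r-r')u\big)\,\kappa(x_{r'}-y)\,\Theta(y,u)\,dy\,du,
	\]
	where $|\partial_u^\beta\Theta|\lesssim\jb v^{2n}\jb u^{-d-1}$ for $|\beta|\le2$.
	The Cauchy--Schwarz inequality in $y$ yields $|I|\lesssim\jb v^{2n}\|\kappa\|_2^2$, which suffices when $\mu=1$.
	If $\mu>1$, write $\kappa=\Delta\kappa_1$ with $\|\kappa_1\|_2\lesssim\mu^{-2}\|\kappa\|_2$.
	Insert this in the first factor and integrate by parts twice in $u$.
	Together with the previous bound, we obtain
	\[
		|I(r,r')|\lesssim\jb v^{2n}\,(1+\mu|r-r'|)^{-2}\,\|\kappa\|_2^2 .
	\]
	Integrating over $J^2$ and against $f_t(z)\,dz$ proves (i).

	Next, change both velocities to average velocities using \eqref{eq:flow}.
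	This shows that
	\[
		\overline\cT(y)\lesssim\int_J\iint|\kappa|\big(y+(r-t)(u-u')\big)\jb u^{-d-1}\jb{u'}^{-d-1}\,du\,du'\,dr,
	\]
	which implies (ii).
	It also implies (iii), because for $0<\theta\le1$ the periodization of $\theta^{-d}\jb{\cdot/\theta}^{-d-1}$ is bounded by $C\theta^{-d}$.
\end{proof}

For $Q:\TT^d\to\RR^d$, the kernel
\[
	g_t[Q](z,z'):=\widetilde Q_t(z,z')\cdot a_t(z)
\]
is centered at time $t$.
In the variable $z'$ this holds by definition, and in $z$ because $a_tf_t=\nabla_vf_t$.
Given a piece $\kappa=\kappa_{\mu,\ell}$ and a terminal time $t'$, we define for $t\le t'$
\begin{equation}
\label{eq:k}
\begin{aligned}
	k_t(z,z')&:=\int_t^{t'}g_r[\kappa]\big(\Phi_{r,t}(z),\Phi_{r,t}(z')\big)\,dr,\\
	D_t(z,z')&:=\nabla_v\big(k_t(z,z')+k_t(z',z)\big).
\end{aligned}
\end{equation}
The kernel $k_t$ is centered at time $t$, and $\int D_t(z,z')f_t(z')\,dz'=0$.
Moreover, $k$ solves the backward equation
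\begin{equation}
\label{eq:backward}
	(\partial_t+\cL_t^z+\cL_t^{z'})k_t=-g_t[\kappa],\qquad k_{t'}=0 .
\end{equation}
The next lemma is where the conditions on the exponents are used.

\begin{lemma}
\label{lem:corrector}
	There are $\eps\in(0,\frac12-s)$ and a sequence $\delta_N\to0$ such that, for every piece $\kappa_{\mu,\ell}$ and all times with
	\begin{equation}
	\label{eq:window}
		0\le t'-t\le\min\big\{t_*,\ \ell^{-2s}\mu^{\eps-1}\big\},
	\end{equation}
	the following bounds hold:
	\begin{gather}
		\|k_t\|_{2,t}\lesssim\big((t'-t)\,\ell^{-2s}/\mu\big)^{1/2},\label{eq:kL2}\\
		N^{3/p-2}\|D_t\|_{p,t}\le\delta_N\,\mu^{-\eps},\label{eq:three}\\
		\big\|\,|\widetilde K_t|\,|D_t|\,\big\|_{1,t}\lesssim\mu^{-\eps}.\label{eq:two}
	\end{gather}
\end{lemma}

\begin{proof}
	Put $\Lambda:=\ell^{-2s}$ and $\vartheta:=(\mu\ell)^{-1}\le1$, so that $\|\kappa\|_2^2\lesssim\Lambda$.
	Let $k^0$ be defined like $k_t$, with $\kappa(x-x')$ in place of $\widetilde\kappa_r(z,z')$.
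	Then $k_t(z,z')=k^0(z,z')-\int k^0(z,\cdot)f_t$, and \eqref{eq:kL2} follows from Lemma \ref{lem:disp}(i).
	Also,
	\[
		D_t(z,z')=\nabla_vk^0(z,z')-\int\nabla_vk^0(z,\cdot)f_t+(\nabla_{v'}k^0)(z',z).
	\]
	Let $D^0$ stand for either $\nabla_vk^0$ or $\nabla_{v'}k^0$, and define $\overline{D^0}$ as in Lemma \ref{lem:disp}.
	Recall that $|\widetilde K_t|\le|K(x-x')|+C$, that $K\in L^p$ and that $\rho_t$ is bounded.
	By Jensen's and H\"older's inequalities, it is therefore enough to estimate $\|D^0\|_{p,t}$ for \eqref{eq:three}, and $\|\overline{D^0}\|_{p'}$ for \eqref{eq:two}.

	\emph{Step 1: splitting in time.}
	Write $D^0=\sum_RD_R$, where $R\ge1/\mu$ runs over powers of two.
	The term $D_{1/\mu}$ collects the times $r-t\le1/\mu$, and for $R>1/\mu$ the term $D_R$ collects the times $R/2<r-t\le R$.
	By \eqref{eq:window} there are $O(\log2\mu)$ nonzero terms, and for these
	\begin{equation}
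	\label{eq:n}
		1\le n:=\mu R\le2\Lambda\mu^\eps .
	\end{equation}
	By \eqref{eq:flow}, a velocity derivative that falls on $\kappa$ produces a factor $r-t$.
	Hence the components of $D_R/n$ are sums of boundedly many terms of the form $C\cT$, built from components of $\kappa$ and of $\mu^{-1}\nabla\kappa$.
	Put $\Gamma:=\vartheta^\sigma\ell^{-\gamma}nR$ and $\phi:=\min\{1,(\ell/R)^d\}$.
	Lemmas \ref{lem:decomp} and \ref{lem:disp} give
	\begin{equation}
	\label{eq:DR}
	\begin{gathered}
		\|\overline{D_R}\|_1=\|D_R\|_{1,t}\lesssim\Gamma\ell^d,\qquad \|\overline{D_R}\|_\infty\lesssim\Gamma\phi,\\
		\|\overline{D_R}\|_2\lesssim\|D_R\|_{2,t}\lesssim\Gamma\ell^{d/2}n^{-1/2}.
	\end{gathered}
	\end{equation}
	Part (iii) of Lemma \ref{lem:disp} is needed here only when $R>\ell\ge1/\mu$, and it applies in that case.

	\emph{Step 2: proof of \eqref{eq:three}.}
	Interpolation between $L^1$ and $L^2$ gives
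	\[
		\|D_R\|_{p,t}\lesssim\Gamma\ell^{d/p}n^{-1/p'}\le n^{1+1/p}/\mu .
	\]
	Sum over $R$, and use \eqref{eq:n} and $1/\mu\le\ell$.
	For $\eps<1/3$ we get
	\[
		N^{3/p-2}\|D^0\|_{p,t}\lesssim\mu^{-\eps}\,N^{3/p-2}\,\ell^{\,1-3\eps-2s(1+1/p)} .
	\]
	Since $\ell_N/2\le\ell\le1$, it suffices to consider the two endpoints.
	At $\ell=1$ we use $p>3/2$.
	At $\ell=\ell_N/2$, up to logarithms and with $\eps=0$, the exponent of $N$ is
	\[
		\frac3p-2+\frac{2s(1+1/p)-1}{d-\gamma}=\frac{5ds-s^2-d-d^2/4}{d(d-\gamma)} .
	\]
	It is negative by \eqref{eq:range}, and it remains negative for small $\eps$.

	\emph{Step 3: proof of \eqref{eq:two}.}
	By \eqref{eq:DR} and the inequality $\|\cdot\|_2^2\le\|\cdot\|_1\|\cdot\|_\infty$,
	\[
		\|\overline{D_R}\|_2^2\lesssim\Gamma^2\ell^d\min\{1/n,\phi\}.
	\]
	Now interpolate between $L^2$ and $L^\infty$.
	Using $d/p'=\gamma-2s$ and $1-2/p'=2s/d$, and writing $y:=R/\ell=n\vartheta$, we obtain
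	\begin{equation}
	\label{eq:key}
	\begin{aligned}
		\|\overline{D_R}\|_{p'}&\lesssim\vartheta^\sigma\Lambda\,n^{1/p}\,R\,\phi^{2s/d}\min\{1,n\phi\}^{1/p'}\\
		&=\vartheta^\sigma\ell^{1-2s}\,n^{1/p}\min\big\{y,\ y^{1-2s},\ n^{1/p'}y^{1-\gamma}\big\}.
	\end{aligned}
	\end{equation}
	The three entries of the minimum correspond to $y\le1$, to $1\le y\le n^{1/d}$ and to $y\ge n^{1/d}$.

	Assume (K1).
	Since $2s<1<\gamma$, the minimum is at most $n^{(1-2s)/d}$.
	It is also at most $y=n/(\mu\ell)$.
	Insert \eqref{eq:n} into both bounds, and use \eqref{eq:eta1} together with $\Lambda^{2+1/p}\le\Lambda^3\le\ell^{-2}$.
	This yields
	\[
		\|\overline{D_R}\|_{p'}\lesssim\mu^{2\eps}\min\big\{\ell^\eta,\ \ell^{-2}\mu^{-1}\big\}\le\mu^{2\eps-\eta/(2+\eta)} .
	\]

	Assume (K2), so that $\gamma>2$.
	Multiply the last two entries of the minimum by $n^{1/p}$ and substitute $y=n\vartheta$.
	For fixed $\vartheta$, the first product increases with $n$, while the second, $n^{2-\gamma}\vartheta^{1-\gamma}$, decreases.
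	They agree at $n=\vartheta^{-d/(d-1)}$, where their value is $\vartheta^{-(d/2+1-s)/(d-1)}$.
	By \eqref{eq:key} and \eqref{eq:eta2},
	\[
		\|\overline{D_R}\|_{p'}\lesssim(\ell\vartheta)^\eta=\mu^{-\eta}.
	\]

	In both cases, summing over $R$ gives \eqref{eq:two} as soon as $4\eps\le\eta/(2+\eta)$.
\end{proof}

We keep this value of $\eps$.
When $U(k_t)$ is differentiated along \eqref{eq:newton}, the difference between the true force and the mean field produces the error
\begin{equation}
\label{eq:Y}
	Y_t(\bz):=\frac1{(N-1)^2}\sum_i\sum_{j\ne i}\sum_{l\ne i}\widetilde K_t(z_i,z_l)\cdot D_t(z_i,z_j).
\end{equation}

\begin{lemma}
\label{lem:error}
	Under \eqref{eq:window},
	\[
		|Y_t|\le|U(B_t)|+C\mu^{-\eps}+\cR_t,
	\]
	where $B_t$ is centered at time $t$, $\|B_t\|_{2,t}\lesssim\mu^{-\eps}$ and $\|\cR_t\|_{1,t}\le\omega_N(\mu)$.
	The numbers $\omega_N(\mu)$ satisfy $\omega_N(\mu)\lesssim\mu^{-\eps}$, and they tend to zero as $N\to\infty$ for each $\mu$.

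	Moreover, for fixed $\mu$ and $m<\infty$, the norms $\|\cdot\|_{m,t}$ of $g_t[\kappa]$, $k_t$ and $B_t$ are bounded uniformly in $N$, $\ell$, $t$ and $t'$.
\end{lemma}

\begin{proof}
	For fixed $\mu$, the functions $\kappa$ and $\nabla\kappa$ are bounded uniformly in $N$ and $\ell$.
	Hence $g_t[\kappa]$, $k_t$ and $D_t$ are bounded by a fixed polynomial in $|v|$ and $|v'|$.

	The terms with $j=l$ in \eqref{eq:Y} contribute at most $2S$, where $S$ is the average of $(|\widetilde K_t||D_t|)(z_i,z_j)$ over all pairs $i\ne j$.
	By \eqref{eq:two}, the mean $\bar S$ of $S$ under $F_t$ is $\lesssim\mu^{-\eps}$, and hence so is $\|S-\bar S\|_{1,t}$.
	For fixed $\mu$, the kernel $|\widetilde K_t||D_t|$ is bounded in $\|\cdot\|_{p,t}$.
	Splitting it at height $\lambda$ gives
	\[
		\|S-\bar S\|_{1,t}\le C_\mu\big(\lambda^{1-p}+\lambda N^{-1/2}\big),
	\]
	which tends to zero for $\lambda=N^{1/4}$.

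	For the terms with $j\ne l$, put $h(z,z',z''):=\widetilde K_t(z,z'')\cdot D_t(z,z')$.
	This kernel has mean zero in $z'$ and in $z''$, and $\|h\|_{p,t}\lesssim\|K\|_p\|D_t\|_{p,t}$.
	An integration by parts in $v$ shows that its mean in $z$ is
	\[
		B_t(z',z''):=-\int\widetilde K_t(z,z'')\cdot a_t(z)\,\big(k_t(z,z')+k_t(z',z)\big)f_t(z)\,dz .
	\]
	Both $B_t$ and $h-B_t$ are centered.
	The contribution of $B_t$ to $Y_t$ is $\frac{N-2}{N-1}U(B_t)$.
	By Lemma \ref{lem:ustat}(ii) and \eqref{eq:three}, the contribution of $h-B_t$ has $L^1$ norm $\lesssim\delta_N\mu^{-\eps}$.
	We let $\cR_t$ be the absolute value of this last contribution plus $2|S-\bar S|$.

	Finally, $\int|\widetilde K_t(z,z'')|\jb v^nf_t(z)\,dz$ is bounded for each $n$, and so is $\int|\widetilde K_t(z,z'')|f_t(z'')\,dz''$.
	The first fact gives the polynomial bound on $B_t$ for fixed $\mu$.
	Both facts, the Cauchy--Schwarz inequality and \eqref{eq:kL2} give
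	\[
		\|B_t\|_{2,t}\lesssim\|k_t\|_{2,t}\lesssim\mu^{s-1/2}\le\mu^{-\eps}. \qedhere
	\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We now return to the interacting system.
For $t_1\in[0,T]$, let $\PP_{t_1}:=e^{-H_{t_1}}\PP$.
This measure is carried by $\{t_1<\zeta\}$, and by \eqref{eq:dom} its mass is at most one.
The theorem will follow from a bound on time intervals whose length does not depend on $L$.

\begin{proposition}
\label{prop:step}
	There is $t_0\in(0,t_*]$ such that, for all $0\le t_1<t_2\le T$ with $t_2-t_1\le t_0$ and every even integer $L\ge2$,
	\[
		\limsup_{N\to\infty}\PP_{t_1}\Big(\sup_{t\in[t_1,t_2]}(H_t-H_{t_1})\ge L\Big)\le e^{-2L}.
	\]
\end{proposition}

\begin{proof}
	\emph{Step 1: stopping.}
	Let $\tau$ be the first time after $t_1$ at which $H-H_{t_1}$ reaches $L$, capped at $t_2$.
	Then $\tau<\zeta$, $\PP_{t_1}$-almost everywhere.
	For $t_1\le t\le\tau$ we have $e^{-H_{t_1}}\le e^Le^{-H_t}$.
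	Hence \eqref{eq:dom} gives, for $t\in[t_1,t_2]$ and $m\ge1$,
	\begin{equation}
	\label{eq:stopped}
		\big\|1_{\{t\le\tau\}}\Psi(\bZ_t)\big\|_{L^m(\PP_{t_1})}\le e^{L/m}\|\Psi\|_{m,t}.
	\end{equation}

	Put $G_t[Q]:=U(g_t[Q])(\bZ_t)$.
	By \eqref{eq:newton} and \eqref{eq:vlasov}, we have $\dot H_t=-G_t[K]$ before time $\zeta$.
	By \eqref{eq:stopped}, the variable $\int_{t_1}^\tau|G_t[Q]|\,dt$ has $L^1(\PP_{t_1})$ norm $\lesssim e^LN\|Q\|_1$.
	Apply this to $K-K^N$ and to the remainders of the series in Lemma \ref{lem:decomp}(iii).
	We get
	\begin{equation}
	\label{eq:sum}
		H_\tau-H_{t_1}\le\cR^0+\sum_{\mu,\ell}\Big|\int_{t_1}^\tau G_t[\kappa_{\mu,\ell}]\,dt\Big|,
	\end{equation}
	where $\cR^0\to0$ in $L^1(\PP_{t_1})$ as $N\to\infty$.

	\emph{Step 2: one piece.}
	Fix $\kappa=\kappa_{\mu,\ell}$, and let $\Lambda:=\ell^{-2s}$ and $w:=t_2-t_1$.
	Let $\cD_j$ be the partition of $[t_1,t_2]$ into $2^j$ equal intervals.
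	Let $j_0$ and $j_1$ be the smallest nonnegative integers such that
	\[
		w2^{-j_0}\le\Lambda\mu^{\eps-1}\qquad\text{and}\qquad w2^{-j_1}\le1/\mu .
	\]
	Then $j_0\le j_1\le\log_2\mu$.

	For $I=[t_I,t_I']\in\cD_j$ with $j\ge j_0$, let $k^I$, $Y^I$, $B^I$ and $\cR^I$ be the objects of the previous subsection with terminal time $t_I'$.
	Condition \eqref{eq:window} holds for $t\in I$.
	If $I\subset[t_1,\tau]$, then the chain rule and \eqref{eq:backward} give
	\begin{equation}
	\label{eq:predict}
		\int_IG_t[\kappa]\,dt=U(k^I_{t_I})(\bZ_{t_I})+\int_IY^I_t(\bZ_t)\,dt .
	\end{equation}

	Put $\xi_I:=1_{\{t_I\le\tau\}}|U(k^I_{t_I})(\bZ_{t_I})|$.
	The interval $[t_1,\tau]$ is a union of intervals of $\cD_{j_0}$, at most one interval of each $\cD_j$ with $j_0<j\le j_1$, and a remainder of length at most $1/\mu$.
	Use \eqref{eq:predict} and Lemma \ref{lem:error} on the full intervals, and the Cauchy--Schwarz inequality on the remainder.
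	This bounds the corresponding term of \eqref{eq:sum} by $M_{\mu,\ell}+\cR_{\mu,\ell}$, where
	\begin{align*}
		M_{\mu,\ell}:={}&\sum_{I\in\cD_{j_0}}\xi_I+\sum_{j=j_0+1}^{j_1}\Big(\sum_{I\in\cD_j}\xi_I^2\Big)^{1/2}+\Big(\frac1\mu\int_{t_1}^\tau G_t[\kappa]^2\,dt\Big)^{1/2}\\
		&+\sum_{j=j_0}^{j_1}\sum_{I\in\cD_j}\int_I1_{\{t\le\tau\}}\big(|U(B^I_t)(\bZ_t)|+C\mu^{-\eps}\big)\,dt,\\
		\cR_{\mu,\ell}:={}&\sum_{j=j_0}^{j_1}\sum_{I\in\cD_j}\int_I1_{\{t\le\tau\}}\cR^I_t(\bZ_t)\,dt .
	\end{align*}
	For each $\mu$ there are $O(\log2\mu)$ values of $\ell$ and of $j$.
	By \eqref{eq:stopped}, Lemma \ref{lem:error} and dominated convergence,
	\begin{equation}
	\label{eq:Rsmall}
		\sum_{\mu,\ell}\|\cR_{\mu,\ell}\|_{L^1(\PP_{t_1})}\lesssim e^L\sum_\mu(\log2\mu)^2\,\omega_N(\mu)\longrightarrow0\qquad\text{as }N\to\infty .
	\end{equation}

	\emph{Step 3: moments.}
	Let $m\ge2$ be even.
	We estimate $M_{\mu,\ell}$ in $L^m(\PP_{t_1})$ by Minkowski's inequality, \eqref{eq:stopped} and Lemma \ref{lem:ustat}(i).
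	By the last assertion of Lemma \ref{lem:error}, the terms containing $C_m$ tend to zero as $N\to\infty$ for fixed $\mu$, $m$ and $L$.
	The remaining terms have a common factor $Cme^{L/m}$, which we omit for the moment.

	By \eqref{eq:kL2}, the first sum in $M_{\mu,\ell}$ contributes $(2^{j_0}w\Lambda/\mu)^{1/2}$.
	If $j_0=0$, this is at most $w^{1/2}\mu^{-\eps}$, because $\Lambda/\mu\le\mu^{2s-1}\le\mu^{-2\eps}$.
	If $j_0>0$, then $2^{j_0}<2w\mu^{1-\eps}/\Lambda$, and the contribution is at most $2w\mu^{-\eps/2}$.
	Each of the $O(\log2\mu)$ square roots contributes $(w\Lambda/\mu)^{1/2}\le w^{1/2}\mu^{-\eps}$; for the last of them we use $\|g_t[\kappa]\|^2_{2,t}\lesssim\Lambda$.
	The final sum contributes $O(w\mu^{-\eps}\log2\mu)$.
	Altogether,
	\begin{equation}
	\label{eq:moment}
		\|M_{\mu,\ell}\|_{L^m(\PP_{t_1})}\le C_1\,m\,e^{L/m}\,t_0^{1/2}\mu^{-\eps/2}+o(1).
	\end{equation}
	The constant $C_1$ does not depend on $m$, $L$, $t_0$, $t_1$, $t_2$, $\mu$, $\ell$ or $N$.
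	The term $o(1)$ is absent when $m=2$.

	\emph{Step 4: conclusion.}
	Let $C_2:=\sum_{\mu,\ell}\mu^{-\eps/2}<\infty$, and choose $t_0\le t_*$ such that $2eC_1C_2t_0^{1/2}\le e^{-2}$.
	Fix $\mu_0$.
	Markov's inequality and \eqref{eq:moment} with $m=L$ give
	\[
		\limsup_{N\to\infty}\PP_{t_1}\Big(\sum_{\mu\le\mu_0}\sum_\ell M_{\mu,\ell}\ge\frac L2\Big)\le\big(2eC_1C_2t_0^{1/2}\big)^L\le e^{-2L}.
	\]
	For $\mu>\mu_0$ we use \eqref{eq:moment} with $m=2$.
	In view of \eqref{eq:sum} and \eqref{eq:Rsmall},
	\[
		\limsup_{N\to\infty}\PP_{t_1}\big(H_\tau-H_{t_1}\ge L\big)\le e^{-2L}+Ce^{L/2}\sum_{\mu>\mu_0}\sum_\ell\mu^{-\eps/2}.
	\]
	Letting $\mu_0\to\infty$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
	Divide $[0,T]$ by times $0=r_0<\dots<r_{n_0}=T$ into intervals of length at most $t_0$.
	Let $L\ge2$ be even, and put $L_n:=2^{n-1}L$ and
	\[
		\pi_n:=\limsup_{N\to\infty}\PP\Big(\sup_{t\le r_n}H_t\ge L_n\Big).
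	\]
	Since $\PP_0=\PP$, Proposition \ref{prop:step} gives $\pi_1\le e^{-2L}$.
	On the event $\{H_{r_n}<L_n\}$ we have $\PP\le e^{L_n}\PP_{r_n}$.
	Applying the proposition on $[r_n,r_{n+1}]$ at level $L_n$, we find
	\[
		\pi_{n+1}\le\pi_n+e^{L_n}e^{-2L_n}\le\pi_n+e^{-L}.
	\]
	Hence $\pi_{n_0}\le n_0e^{-L}$.
	As $n_0$ does not depend on $L$, this implies \eqref{eq:main} with $c=2^{1-n_0}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:clt}}

\begin{proof}[Proof of Proposition \ref{prop:clt}]
	An integration by parts gives
	\[
		A_r\varphi(z')=-\iint K(y)\cdot(\varphi\nabla_vf_r)(x'+y,v)\,dy\,dv,
	\]
	so $A_r$ is bounded on $C^1_b(\DD)$, uniformly in $r$.
	Picard iteration for the equation
	\[
		\varphi_r=\varphi\circ\Phi_{t,r}+\int_r^t(A_u\varphi_u)\circ\Phi_{u,r}\,du
	\]
	therefore yields a $C^1$ solution of \eqref{eq:dual} that is bounded in $C_b^1(\DD)$, and it is unique in this class.

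	The kernel $\widetilde K_r(z,z')\cdot\nabla_v\varphi_r(z)$ has mean zero in $z'$.
	Its mean in $z$ is $A_r\varphi_r(z')-\int(A_r\varphi_r)f_r$.
	Let $h_r$ be the centered kernel obtained by subtracting this mean.
	By \eqref{eq:newton}, \eqref{eq:vlasov} and \eqref{eq:dual}, before time $\zeta$,
	\[
		\frac d{dr}W^N_r(\varphi_r)=N^{-1/2}\,U(h_r)(\bZ_r).
	\]
	Split $K$ at height $\lambda=N^{2/p}$, keeping $f$ and $\varphi_r$ fixed.
	This writes $h_r$ as a sum of two centered kernels.
	Use Lemma \ref{lem:ustat}(i) with $m=2$ for the bounded one, and the triangle inequality for the other.
	Uniformly in $r$,
	\[
		N^{-1/2}\|U(h_r)\|_{1,r}\le C_\varphi\big(N^{-1/2}\lambda^{1-p/2}+N^{1/2}\lambda^{1-p}\big)=2C_\varphi N^{2/p-3/2}.
	\]
	This tends to zero because $p>3/2$.
	By \eqref{eq:transfer}, $W^N_t(\varphi)-W^N_0(\varphi_0)\to0$ in probability.
	The last assertion follows from the central limit theorem for the independent variables $\varphi_0(Z^i_0)$.
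\end{proof}

\end{document}
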